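# Every hyponormal operator has a nontrivial invariant subspace

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the invariant subspace problem for hyponormal operators. More generally, a Hilbert space operator has a nontrivial invariant subspace whenever the positive and negative parts of its self-commutator have different traces, or its self-commutator is trace class and its principal function is nonzero. We treat the self-commutator as the mass of a Newtonian potential in $\mathbb R^4$. A head–tail decomposition of this mass gives a compact map intertwining the operator with a normal operator. A random sampling argument turns any such map into an invariant subspace.

## 1. Introduction

Operators are bounded and act on a complex Hilbert space $H$ of dimension greater than one. Subspaces are closed. A subspace is *hyperinvariant* for $T$ if it is invariant under every operator commuting with $T$. Write
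$$D=T^*T-TT^*=D_+-D_-,$$
where $D_\pm$ are the positive and negative parts. The operator $T$ is *hyponormal* if $D\ge0$.

### Known results

S. Brown [5] proved in 1978 that subnormal operators have nontrivial invariant subspaces. For hyponormal operators the main results are the following.

- Berger [3] obtained invariant subspaces for all sufficiently high powers of $T$.
- Brown [6] obtained invariant subspaces when the spectrum is thick, that is, when rational functions are not dense in $C(\sigma(T))$.
- Müller and Tomilov [13] treated the case where the polynomial hull of $\sigma(T)$ is convex.

Recently Guo, Jiang, Wang and Zhu [8] extended [5] to trace-class perturbations of subnormal operators. Ji, Jiang and Wang [9] extended this to operators $T$ for which a nonconstant holomorphic function of $T$ is such a perturbation.

A solution of the hyponormal problem was claimed in the *Georgian Mathematical Journal* (doi:10.1515/gmj-2021-2124; compare [11]), but the problem is recorded as open in June 2026 in [13].

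### New results

**Theorem A.** *Every hyponormal operator has a nontrivial invariant subspace.*

This follows from a more general statement.

**Theorem B.** *Suppose that $\operatorname{tr}D_-<\operatorname{tr}D_+\le\infty$. Then $T$ has a nontrivial invariant subspace. If $T$ has a cyclic vector, then $T$ has a nontrivial hyperinvariant subspace.*

By passing to $T^*$, the first conclusion holds whenever $\operatorname{tr}D_+\ne\operatorname{tr}D_-$.

**Theorem C.** *The operator $T$ has a nontrivial invariant subspace in each of the following cases.*

1. *$T$ is the sum of a hyponormal operator and a trace-class operator.*
2. *$D$ is trace class and the principal function of $T$ is not zero.*
3. *$T$ is $p$-hyponormal, that is, $(T^*T)^p\ge(TT^*)^p$, for some $p\in(0,1]$.*

In part 1, the case of a normal summand is due to [8]. That is the only place where we use [8]. We make no claim about hyperinvariant subspaces of noncyclic hyponormal operators.

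### Method and credit

Sections 3 and 4 resemble Nazarov's argument in Eremenko and Zhang [7, Theorem 1.4 and Section 7]. It shows, with no growth assumption, that a Cauchy sum with summable residues and nonzero total residue has infinitely many zeros. One splits the sum into a finite head and a tail of small mass. The tail is negligible outside a small exceptional set, and the total mass seen at infinity forces the conclusion.

In this analogy, $D$ stands in place of the residues and $\operatorname{tr}D$ in place of their sum. Our exceptional sets are measured by area, so we do not need the analytic capacity estimates of [7], nor its quasiconformal construction.

The determinants in Section 3 are related to those of principal function theory [12]. Taking their Laplacian in four dimensions is suggested by instanton calculations [14]. The iteration in Section 2 is in the spirit of Brown's technique [5, 6], and its random step is a variant of Maurey's empirical method.

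Inner products are linear in the first variable. We write $x\otimes x$ for the operator $v\mapsto\langle v,x\rangle x$, and $dA$ for area measure.

## 2. Compact intertwiners give invariant subspaces

**Theorem 2.1.** *Let $T$ be a nonscalar operator on a separable space $H$, and let $\nu$ be a finite positive Borel measure of compact support in $\mathbb C$. Suppose that $X:H\to L^2(\nu)$ is nonzero and compact, and that*
$$XTv=z\,Xv\qquad(v\in H).$$
*Then $T$ has a nontrivial invariant subspace. If $T$ is cyclic, it has a nontrivial hyperinvariant subspace.*

Let $\mu$ be a finite positive measure. Call an operator $Y:H\to L^2(\mu)$ *nowhere bounded* if
$$\sup_{\|v\|\le1}\|Yv\|_{L^\infty(Q,\mu)}=\infty\quad\text{whenever }\mu(Q)>0.$$

**Lemma 2.2.** *There is an absolute constant $N$ with the following property. Let $Y:H\to L^2(\mu)$ be nowhere bounded and let $\tau>0$. Every set of positive measure contains a set $S$ of positive measure for which there are $v\in H$ and $p\in(0,\|Y\|^2]$ such that*

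- (a) $|1-Yv|\le 1/8$ *on* $S$;
- (b) $p\|v\|^2\le N\mu(S)$;
- (c) $\left(\int_S|Yw|\,d\mu\right)^2\le4p\,\mu(S)\|w\|^2$ *for all* $w\in H$;
- (d) $\mu(S)\le\tau p$.

*Proof.* The given set contains a set $Q$ of positive measure on which $|Yw_0|>\tau^{-1/2}$ for some unit vector $w_0$. Put
$$p=\sup\bigl\{t^2\mu(Q\cap\{|Yw|>t\}):\ t>0,\ \|w\|\le1\bigr\}.$$
Then $\mu(Q)/\tau\le p\le\|Y\|^2$, so every $S\subset Q$ satisfies (d). It also satisfies (c), since for $\|w\|\le1$
$$\int_S|Yw|\,d\mu\le\int_0^\infty\min\{\mu(S),p/t^2\}\,dt=2\sqrt{p\,\mu(S)}.$$

Choose $t>0$ and $\|w\|\le1$ with $\mu(Q\cap\{|Yw|>t\})\ge p/(2t^2)$. Since $\mu(Q\cap\{|Yw|>2t\})\le p/(4t^2)$, we get
$$\mu(Q\cap\{t<|Yw|\le2t\})\ge p/(4t^2).$$
The annulus $t\le|\zeta|\le2t$ is covered by an absolute number $n_0$ of disks of radius $t/8$ centered in the annulus. For one of the centers $\zeta_0$, the set
$$S=Q\cap\{|Yw-\zeta_0|\le t/8\}$$
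has measure at least $p/(4n_0t^2)$. Then $v=w/\zeta_0$ satisfies (a) and (b) with $N=4n_0$. ∎

For $x\in H$ and $k\in L^\infty(\nu)$ define the overlap
$$\mathcal E(x,k)=\int|Xx|\,|k|\,d\nu.$$

**Lemma 2.3.** *Let $X:H\to L^2(\nu)$ be compact and nowhere bounded, and put $K=4(N+6)$. If $\mathcal E(x,k)<\varepsilon$, there are $x'\in H$ and $k'\in L^\infty(\nu)$ with*
$$\mathcal E(x',k')<\varepsilon/2,\qquad \|x'-x\|^2+\|X^*k'-X^*k\|^2\le K\varepsilon .$$

*Proof.* We may assume $k\neq0$.

**Normalization.** Choose $\theta>0$ with
$$\int(|Xx|+\theta)|k|\,d\nu<\varepsilon,\qquad \theta\int|k|\,d\nu<\varepsilon/16.$$
Choose a measurable function $h$ with $|h|=|Xx|+\theta$ and $|h-Xx|=\theta$. Put
$$d\mu=|hk|\,d\nu,\qquad Yv=Xv/h.$$
The total mass of $\mu$ is less than $\varepsilon$. The operator $Y:H\to L^2(\mu)$ is compact, because $\|Yv\|^2\le\theta^{-1}\|k\|_\infty\|Xv\|^2$. For every measurable set $S$,
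$$|\langle w,X^*(k1_S)\rangle|\le\int_S|Yw|\,d\mu. \tag{2.1}$$

Fix $\delta>0$ with $\delta^2+\delta\sqrt N\le1/16$. By compactness there is a finite-dimensional subspace $F$ with $\|Y|_{F^\perp}\|\le\delta$. Let $(e_l)$ be an orthonormal basis of $F$, and choose $\tau>0$ with $\tau\sum_l\|Ye_l\|^2\le\varepsilon$.

The restriction $Y|_{F^\perp}$ is nowhere bounded. Indeed, any set of positive $\mu$-measure has a subset $Q$ of positive measure on which $k\ne0$ and on which $h$ and all $Xe_l$ are bounded. If $Y|_{F^\perp}$ were bounded into $L^\infty(Q)$, then $X$ would be too.

**Partition.** Apply Lemma 2.2 to $Y|_{F^\perp}$. A maximal disjoint family of the sets it provides is countable and covers $\mu$-almost every point. Keep finitely many of them, $S_1,\dots,S_n$, so that the complement $R$ of their union satisfies $\|Y\|^2\mu(R)\le\varepsilon$. Let $v_j\in F^\perp$ and $p_j\in(0,\delta^2]$ be the associated data, and put
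$$y_j=X^*(k1_{S_j}),\qquad y_R=X^*(k1_R).$$

By (2.1), $\|y_R\|^2\le\varepsilon$. Estimate the component of $y_j$ in $F^\perp$ by (2.1) and (c). Estimate its component in $F$ by (2.1), Cauchy–Schwarz and (d). This gives
$$\|y_j\|^2\le4p_j\,\mu(S_j)+\tau p_j\sum_l\int_{S_j}|Ye_l|^2d\mu .$$
Together with (b), we obtain
$$\sum_j\frac{\|y_j\|^2}{p_j}\le5\varepsilon,\qquad \sum_jp_j\|v_j\|^2\le N\varepsilon. \tag{2.2}$$

**Sampling.** Let $\beta_j\in\{0,1\}$ be independent random variables with $\mathbb P(\beta_j=1)=p_j$. Put
$$m=\sum_j\frac{\beta_j}{p_j}1_{S_j},\qquad u=\sum_j(\beta_j-p_j)v_j,\qquad k'=mk,\qquad x'=x-u.$$
Then $X^*k'-X^*k=\sum_j(\beta_j/p_j-1)y_j-y_R$. By independence and (2.2),
$$\mathbb E\bigl(\|x'-x\|^2+\|X^*k'-X^*k\|^2\bigr)\le(N+6)\varepsilon. \tag{2.3}$$

Next,
$$\mathcal E(x',k')\le\theta\int m|k|\,d\nu+\int m\,|1-Yu|\,d\mu .$$
Since $\mathbb Em\le1$, the first term has expectation at most $\varepsilon/16$. For the second, put $G=(\sum_jp_j|Yv_j|^2)^{1/2}$. On $S_i$, independence and (a) give
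$$\mathbb E\bigl(m|1-Yu|\bigr)=\mathbb E\Bigl|1-(1-p_i)Yv_i-\sum_{j\ne i}(\beta_j-p_j)Yv_j\Bigr|\le\frac18+\delta^2+G.$$
Because $v_j\in F^\perp$, (2.2) gives $\int G^2d\mu\le\delta^2N\varepsilon$. Hence $\int G\,d\mu\le\delta\sqrt N\,\varepsilon$, and
$$\mathbb E\,\mathcal E(x',k')\le\Bigl(\frac1{16}+\frac18+\frac1{16}\Bigr)\varepsilon=\frac\varepsilon4. \tag{2.4}$$

By (2.4), (2.3) and Markov's inequality, the two required inequalities fail with probability at most $1/2$ and $1/4$ respectively. So some outcome satisfies both. ∎

*Proof of Theorem 2.1.* If $T^*$ has an eigenvalue $\bar\lambda$, the closure of $(T-\lambda)H$ is a nontrivial hyperinvariant subspace. Assume that $T^*$ has no eigenvalue. In particular $\dim H=\infty$.

Let $V\subset H$ be a countable dense $T$-invariant vector space over $\mathbb Q(i)$. Restrict $\nu$ to the set where some $Xv$, $v\in V$, is nonzero.

Then $X$ is nowhere bounded. Otherwise $X$ is bounded into $L^\infty(Q)$ for some $Q$ with $\nu(Q)>0$. For almost every $\lambda\in Q$, the map $v\mapsto(Xv)(\lambda)$ on $V$ then extends to a nonzero bounded linear functional $\ell$ on $H$ with $\ell\circ T=\lambda\ell$. This gives an eigenvalue of $T^*$.

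Fix $\varepsilon>0$ with $\sum_{j\ge0}(K\varepsilon2^{-j})^{1/2}<1$. Choose $k_0\in L^\infty(\nu)$ with $\|X^*k_0\|=1$. Since $X$ is compact, there is a unit vector $x_0$ with $\mathcal E(x_0,k_0)<\varepsilon$.

Iterating Lemma 2.3 gives pairs $(x_j,k_j)$ with $\mathcal E(x_j,k_j)<2^{-j}\varepsilon$ and norm limits
$$x=\lim x_j,\qquad y=\lim X^*k_j.$$
Both limits are nonzero by the choice of $\varepsilon$. If an operator $B$ satisfies $XBv=\varphi Xv$ for all $v$, with $\varphi\in L^\infty(\nu)$, then
$$|\langle Bx,y\rangle|=\lim_j\Bigl|\int\varphi\,(Xx_j)\,\overline{k_j}\,d\nu\Bigr|\le\|\varphi\|_\infty\lim_j\mathcal E(x_j,k_j)=0. \tag{2.5}$$
Taking $B=T^n$, $n\ge0$, shows that the invariant subspace generated by $x$ is orthogonal to $y$. It is therefore nontrivial.

Now let $\xi$ be cyclic and let $B$ commute with $T$. After our restriction of $\nu$, cyclicity gives $X\xi\ne0$ almost everywhere. Put $\varphi=XB\xi/X\xi$. The identity $XBv=\varphi Xv$ holds for $v=f(T)\xi$ with $f$ a polynomial. It extends to all $v$ by convergence in measure. Hence
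$$\|\varphi^nX\xi\|\le\|X\|\,\|B\|^n\|\xi\|\quad\text{for all }n,$$
so $|\varphi|\le\|B\|$ almost everywhere. By (2.5), the closure of $\{Bx:BT=TB\}$ is a nontrivial hyperinvariant subspace. ∎

## 3. Determinants as Newtonian potentials

Write points of $\mathbb R^4=\mathbb C^2$ as $q=(z,w)$, and put
$$s=|w|^2,\qquad L=\log(1/s),\qquad \Pi=\{w=0\}.$$
On functions of $(z,s)$, one quarter of the Laplacian of $\mathbb R^4$ is
$$\Box=\partial_z\partial_{\bar z}+s\,\partial_s^2+\partial_s .$$
Call a smooth function $U(z,s)$, defined for $s>0$, a *potential of mass $M<\infty$* if
$$U\ge0,\qquad \Box U\le0,\qquad (|z|^2+s)\,U\to M\ \text{ as }|z|^2+s\to\infty .$$

**Lemma 3.1.** *Let $U$ be a potential of mass $M$. There is a positive measure $\sigma$ on $\mathbb C^2$ of mass $M$ such that $U(q)=\int|q-q'|^{-2}d\sigma(q')$ off $\Pi$. Moreover:*

(i) *For every open disk $\Omega\subset\mathbb C$ of radius $r$,*
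$$\int_\Omega U(z,s)\,dA\le2\pi M\operatorname{arsinh}\frac r{\sqrt s},\qquad \liminf_{s\to0}\frac1L\int_\Omega U(z,s)\,dA\ge\pi\,\sigma(\Omega\times\{0\}).$$

(ii) *The limit $\gamma_U(z)=\lim_{s\to0}U(z,s)/L$ exists for almost every $z$, and $\int\gamma_U\,dA\le\pi M$.*

Note that $2\operatorname{arsinh}(r/\sqrt s)\sim L$ as $s\to0$.

*Proof.* The plane $\Pi$ is a closed polar subset of $\mathbb R^4$. So $U$ extends to a nonnegative superharmonic function on $\mathbb R^4$. By the Riesz decomposition theorem,
$$U=c_0+\int|q-q'|^{-2}d\sigma(q')$$
with a constant $c_0\ge0$; see [2, Chapters 4 and 5] for both facts. The mean of $U$ over the sphere $|q|=R$ is $c_0+\int\max(R,|q'|)^{-2}d\sigma$. Multiplying by $R^2$ and letting $R\to\infty$ gives $c_0=0$ and $\sigma(\mathbb C^2)=M$.

(i) Since $U$ does not depend on $\arg w$, we may average the kernel over $\arg w$. With $d=|z-z'|$, the average is
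$$\Bigl[\bigl(d^2+(\sqrt s-|w'|)^2\bigr)\bigl(d^2+(\sqrt s+|w'|)^2\bigr)\Bigr]^{-1/2}\le\kappa_s(d):=\frac1{d\sqrt{d^2+s}}. \tag{3.1}$$
The integral of $\kappa_s(|z-z'|)$ over $z\in\Omega$ is largest when $z'$ is the center of $\Omega$. It then equals $2\pi\operatorname{arsinh}(r/\sqrt s)$, which proves the upper bound.

For $z'\in\Omega$ we have $\int_\Omega(|z-z'|^2+s)^{-1}dA(z)\sim\pi L$. Fatou's lemma gives the lower bound.

(ii) Let $\tau$ be a finite positive measure on $\mathbb C$. At almost every $z$ it has a finite symmetric derivative $\tau'(z)$ with respect to area. At such a point, both
$$\int\frac{d\tau(z')}{|z-z'|^2+s}\qquad\text{and}\qquad\int\kappa_s(|z-z'|)\,d\tau(z')$$
equal $(\pi\tau'(z)+o(1))L$. To see this, integrate over level sets. Both kernels decrease with distance, are bounded uniformly in $s$ away from $z$, and have area integral $\sim\pi L$ over each fixed disk centered at $z$.

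Let $\tau_0=\sigma|_\Pi$. For $n\ge1$, let $\tau_n$ be the projection to the $z$-plane of the restriction of $\sigma$ to $\{0<|w'|<1/n\}$. The part of $\sigma$ in $\{|w'|\ge1/n\}$ contributes $O(1)$ to $U$ as $s\to0$. By (3.1), almost everywhere,
$$\pi\tau_0'\le\liminf_{s\to0}U/L\le\limsup_{s\to0}U/L\le\pi\tau_0'+\pi\tau_n' .$$
Since $\int\tau_n'\,dA\le\tau_n(\mathbb C)\to0$, we conclude that $\gamma_U=\pi\tau_0'$ almost everywhere. ∎

Now fix an operator $T$. For $z\in\mathbb C$ and $s>0$ put
$$Z=T-z,\qquad a=(ZZ^*+s)^{-1},\qquad b=(Z^*Z+s)^{-1}.$$
Note that $Z^*Z=ZZ^*+D$. Call a trace-class operator $C$ *admissible* if $C\ge0$ or $C=D$. For admissible $C$ define
$$a_C=(ZZ^*+s+C)^{-1},\qquad \Phi_C(z,s)=\log\det(1+Ca).$$
The function $\Phi_C$ is real and smooth. As $|z|^2+s\to\infty$, we have $(|z|^2+s)a\to1$ in norm, and hence
$$(|z|^2+s)\,\Phi_C\to\operatorname{tr}C. \tag{3.2}$$

Multiplicativity of the determinant gives
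$$\Phi_C-\Phi_{C'}=\log\det\bigl(1+a_{C'}^{1/2}(C-C')a_{C'}^{1/2}\bigr). \tag{3.3}$$
A positive trace-class operator $W$ satisfies $1\le\|1+W\|\le\det(1+W)\le e^{\operatorname{tr}W}$. So for $C'\le C$,
$$0\le\Phi_C-\Phi_{C'}\le\operatorname{tr}\bigl((C-C')a_{C'}\bigr),\qquad a_{C'}\le e^{\Phi_C-\Phi_{C'}}\,a_C. \tag{3.4}$$

**Lemma 3.2.** *Put $J(W)=ZWZ^*+sW$. For every admissible $C$,*
$$\Box\Phi_C=-\operatorname{tr}\bigl[(a-a_C)\,J(b-a_C)\bigr].$$
*In particular, if $D$ is trace class, then $\Box\Phi_D=0$.*

*Proof.* Write $c=a_C$ and $P=a-c=cCa$. Then $P$ is smooth in trace norm. For any first-order partial derivative $\partial$,
$$\partial\Phi_C=\operatorname{tr}\bigl[(1+Ca)^{-1}C\,\partial a\bigr]=-\operatorname{tr}\bigl[P\,\partial(ZZ^*+s)\bigr].$$
Thus $\partial_z\Phi_C=\operatorname{tr}(PZ^*)$ and $\partial_s\Phi_C=-\operatorname{tr}P$. Also
$$\partial_{\bar z}P=aZa-cZc=aZP+PZc,\qquad -\partial_sP=a^2-c^2=aP+Pc.$$
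Therefore
$$\Box\Phi_C=\operatorname{tr}\bigl[P\,(Z^*aZ+ZcZ^*+sa+sc-2)\bigr].$$
From $aZ=Zb$ we get $Z^*aZ=1-sb$ and $sa=1-ZbZ^*$. So the expression in parentheses equals $J(c-b)$. The last assertion holds because $a_D=b$. ∎

The next statement is the tail estimate on which the proof rests.

**Corollary 3.3.** *Let $0\le C'\le C$ be trace class, with $C\ge D$. Then $\Phi_C-\Phi_{C'}$ is a potential of mass $\operatorname{tr}(C-C')$. Moreover, for every disk $\Omega$ of radius $r$ and every $x\in H$,*
$$\int_\Omega\langle a_Cx,x\rangle\,dA\le2\pi\operatorname{arsinh}(r/\sqrt s)\,\|x\|^2. \tag{3.5}$$

*Proof.* We have $a_C\le a_{C'}\le a$ and $a_C\le b$. Since $J$ preserves order,
$$\operatorname{tr}\bigl[(a-a_C)J(b-a_C)\bigr]\ge\operatorname{tr}\bigl[(a-a_{C'})J(b-a_C)\bigr]\ge\operatorname{tr}\bigl[(a-a_{C'})J(b-a_{C'})\bigr].$$
Hence $\Box(\Phi_C-\Phi_{C'})\le0$. The first assertion now follows from (3.2) and (3.4).

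Apply it to the pair $C\le C+t\,x\otimes x$, where $t>0$. By (3.3), the function $\log(1+t\langle a_Cx,x\rangle)$ is a potential of mass $t\|x\|^2$. Use Lemma 3.1(i), divide by $t$, and let $t\to0$ to get (3.5). ∎

Suppose now that $D$ is trace class. By Corollary 3.3 with $C'=0$, the function $\Phi_{D_+}$ is a potential. Denote its measure by $\sigma_T$. It has mass $\operatorname{tr}D_+$.

By (3.3), $\Phi_{D_+}-\Phi_D=\log\det(1+D_-b)$. This is the corresponding potential for $T^*$, evaluated at $(\bar z,s)$. Its measure $\tilde\sigma$ is the image of $\sigma_{T^*}$ under $(z,w)\mapsto(\bar z,w)$, and has mass $\operatorname{tr}D_-$.

Since $\Phi_D$ is harmonic off $\Pi$, we have
$$\sigma_T=\tilde\sigma\ \text{ off }\Pi,\qquad\text{and so}\qquad \sigma_T(\Pi)-\sigma_{T^*}(\Pi)=\operatorname{tr}D. \tag{3.6}$$
Thus nonzero total mass at infinity forces mass onto the plane $\Pi$.

## 4. Head and tail: construction of the intertwiner

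**Theorem 4.1.** *Suppose that $D$ is trace class, that $\sigma_T(\Pi)>0$, and that $T$ has a cyclic vector $\xi$. Then there are a bounded Borel set $E\subset\mathbb C$ of positive area and a compact operator $X:H\to L^2(E,dA)$ such that $X\xi=1$ and $XTv=z\,Xv$ for all $v\in H$.*

*Proof.* Choose an open disk $\Omega$ with $\alpha=\sigma_T(\Omega\times\{0\})>0$.

**Step 1. Splitting the mass.** By cyclicity, there are polynomials $f_1,\dots,f_n$ such that
$$W=\sum_jf_j(T)\xi\otimes f_j(T)\xi\quad\text{satisfies}\quad\operatorname{tr}|D_+-W|<\alpha/3 .$$
Put
$$C_0=\xi\otimes\xi,\qquad C_1=C_0+W,\qquad C_2=C_1+|D_+-W|.$$
Then $C_2\ge D_+\ge D$. By Corollary 3.3, $\Phi_{C_2}$ is a potential, and the *tail*
$$U=\Phi_{C_2}-\Phi_{C_1}$$
is a potential of mass less than $\alpha/3$.

We compare the *head* $\Phi_{C_1}$ with
$$\phi=\Phi_{C_0}=\log(1+\langle a\xi,\xi\rangle).$$
Write $c=a_{C_0}$. Since $c^{-1}\ge\xi\otimes\xi$ and $c^{-1}\ge ZZ^*$, we have $\|c^{1/2}\xi\|\le1$ and $\|c^{1/2}Z\|\le1$. Polynomial division gives
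$$f_j(T)\xi=f_j(z)\xi+Z\,v_j(z),$$
where $v_j$ is an $H$-valued polynomial. So $\|c^{1/2}f_j(T)\xi\|\le|f_j(z)|+\|v_j(z)\|$. By (3.4), there is a constant $A_0$ such that
$$0\le\Phi_{C_1}-\phi\le\sum_j\|c^{1/2}f_j(T)\xi\|^2\le A_0\qquad(z\in\Omega,\ s>0).$$
Consequently
$$\phi+U\le\Phi_{C_2}\le\phi+U+A_0\qquad(z\in\Omega,\ s>0). \tag{4.1}$$

**Step 2. A set on which the head dominates.** By (4.1) and Lemma 3.1(ii), the limit $\gamma=\lim_{s\to0}\phi/L$ exists almost everywhere in $\Omega$. Since $0\le\phi\le\log(1+\|\xi\|^2/s)$, dominated convergence gives
$$\frac1L\int_\Omega\phi\,dA\to\int_\Omega\gamma\,dA.$$
By (3.4) and (4.1), $\phi\ge\Phi_{D_+}-U-A_0$. Apply the lower bound of Lemma 3.1(i) to $\Phi_{D_+}$ and the upper bound to $U$. With Lemma 3.1(ii), this yields
$$\int_\Omega\gamma\,dA\ge\pi\alpha-\frac{\pi\alpha}3>\frac{\pi\alpha}3\ge\int_\Omega\gamma_U\,dA.$$

So $\gamma>\gamma_U$ on a set of positive area. By countable subadditivity, there are rational numbers $\eta>0$ and $s_0\in(0,1)$ for which the Borel set
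$$E=\{z\in\Omega:\ \phi(z,s)-U(z,s)\ge2\eta L\ \text{ for all }0<s\le s_0\}$$
has positive area. On this set,
$$e^{-\phi}\le e^{U-\phi}\le s^{2\eta}\qquad(0<s\le s_0). \tag{4.2}$$

**Step 3. Passing to the limit.** For $s>0$ define $X_s:H\to L^2(E,dA)$ by
$$(X_sx)(z)=\langle x,c(z,s)\xi\rangle.$$
Since $\|c\xi\|\le\|\xi\|/s$, each $X_s$ is Hilbert–Schmidt.

Put $t=\langle a\xi,\xi\rangle$, so that $e^\phi=1+t$ and $c\xi=a\xi/(1+t)$. Then
$$\|Z^*c\xi\|^2+s\|c\xi\|^2=\langle a^{-1}c\xi,c\xi\rangle=\frac t{(1+t)^2}\le e^{-\phi}. \tag{4.3}$$
Since $sc\le1$, inequalities (3.4) and (4.1) give
$$s\|cx\|^2\le\langle cx,x\rangle\le e^{U+A_0}\langle a_{C_2}x,x\rangle. \tag{4.4}$$

Now $\partial_sc=-c^2$. Combining (4.2), (4.3) and (4.4), we get for $z\in E$ and $s\le s_0$
$$|s\,\partial_s(X_sx)(z)|^2=s^2|\langle cx,c\xi\rangle|^2\le e^{A_0}s^{2\eta}\langle a_{C_2}x,x\rangle.$$
Integrate over $E$ and apply (3.5). This gives
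$$\|\partial_sX_s\|\le\mathrm{const}\cdot s^{\eta-1}\sqrt{\log(1/s)}\qquad(0<s\le s_0).$$
The right side is integrable at $s=0$. Hence $X_s$ converges in operator norm, as $s\to0$, to a compact operator $X$.

Finally, on $E$, (4.2) and (4.3) give
$$|X_sTx-z\,X_sx|=|\langle x,Z^*c\xi\rangle|\le s^\eta\|x\|,\qquad |1-X_s\xi|=e^{-\phi}\le s^{2\eta}.$$
Letting $s\to0$ yields $XTx=z\,Xx$ and $X\xi=1$. ∎

## 5. Proofs of the main theorems

**Proof of Theorem B.** If $T$ has no cyclic vector, every nonzero vector generates a nontrivial invariant subspace. So let $\xi$ be cyclic. Then $H$ is separable, and $T$ is not scalar because $D\neq0$.

We show that $D$ is trace class by an argument of Berger–Shaw type [4]. Let $P_n$ be the orthogonal projection onto the span of $\xi,T\xi,\dots,T^{n-1}\xi$. The operator $(1-P_n)TP_n$ has rank at most one. So, with $\|\cdot\|_2$ the Hilbert–Schmidt norm,
$$\operatorname{tr}(P_nDP_n)=\|TP_n\|_2^2-\|P_nT\|_2^2\le\|(1-P_n)TP_n\|_2^2\le\|T\|^2 .$$
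Since $P_n\uparrow1$, it follows that $\operatorname{tr}D_+\le\operatorname{tr}D_-+\|T\|^2<\infty$.

Now (3.6) gives $\sigma_T(\Pi)\ge\operatorname{tr}D>0$. Theorem 4.1 provides a nonzero compact intertwiner. Theorem 2.1 then provides a nontrivial hyperinvariant subspace. ∎

**Proof of Theorem A.** If $D=0$, use the spectral theorem. Otherwise $\operatorname{tr}D_-=0<\operatorname{tr}D_+$, and Theorem B applies. ∎

**Proof of Theorem C.**

*Part 1.* Let $T=T_0+T_1$, where $T_0$ is hyponormal with self-commutator $D_0$ and $T_1$ is trace class. We may assume that $H$ is separable and infinite-dimensional.

If $D_0=0$, we use [8, Theorem 1.2], which states that every trace-class perturbation of a subnormal operator on such a space has a nontrivial invariant subspace.

Suppose $D_0\ne0$. Then $D=D_0+R$, where $R$ is self-adjoint, trace class and of trace zero. Since $D\ge-|R|$, the operator $D_-$ is trace class. Summing over an orthonormal basis gives
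$$\operatorname{tr}D_+-\operatorname{tr}D_-=\operatorname{tr}D_0\in(0,\infty].$$
So Theorem B applies.

*Part 2.* The principal function is the compactly supported function $g\in L^1(dA)$ determined by the Helton–Howe and Carey–Pincus trace formula [12, Chapter X]:
$$\operatorname{tr}[f_1(T,T^*),f_2(T,T^*)]=\frac1\pi\int(\bar\partial f_1\,\partial f_2-\partial f_1\,\bar\partial f_2)\,g\,dA.$$
Here $f_1,f_2$ are polynomials, and the factors may be taken in any order.

Suppose that $T$ has no nontrivial invariant subspace. Then the same holds for $T^*$, and both operators are cyclic and nonscalar. Theorems 4.1 and 2.1 force $\sigma_T(\Pi)=\sigma_{T^*}(\Pi)=0$. By (3.6), $\sigma_T=\tilde\sigma$. Hence $\Phi_D\equiv0$, and so $\operatorname{tr}(a-b)=-\partial_s\Phi_D\equiv0$.

Expanding in powers of $1/s$, we get for all $z\in\mathbb C$ and $n\ge1$
$$0=\operatorname{tr}\bigl((Z^*Z)^n-(ZZ^*)^n\bigr)=\operatorname{tr}\bigl[Z^*,Z(Z^*Z)^{n-1}\bigr]=\frac n\pi\int|\zeta-z|^{2n-2}g(\zeta)\,dA(\zeta).$$
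The last expression is a polynomial in $z$ and $\bar z$. Comparing coefficients shows that all moments $\int\zeta^j\bar\zeta^k g\,dA$ vanish. Thus $g=0$.

*Part 3.* We use the reduction of Jung, Ko and Pearcy [10]. We may assume that $T$ is injective with dense range. Then $T=V|T|$ with $V$ unitary. The operator $\tilde T=|T|^{1/2}V|T|^{1/2}$ is again injective with dense range. By Aluthge's theorem [1], it is $\min(1,p+\frac12)$-hyponormal.

If $\tilde T$ has a nontrivial invariant subspace, there are $x,y\ne0$ with $\langle\tilde T^nx,y\rangle=0$ for all $n\ge0$. Then
$$\langle T^nV|T|^{1/2}x,\ |T|^{1/2}y\rangle=\langle\tilde T^{n+1}x,y\rangle=0\qquad(n\ge0),$$
so $T$ has one too. Two applications of the transform give a hyponormal operator, and Theorem A finishes the proof. ∎
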